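\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coker}{Coker}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Quadric bundles of small degree and stable rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
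We show that a very general quadric bundle over $\PP^n$, $n\ge3$, with coefficients of degree $d\ge3$ is not retract rational, hence not stably rational, if its rank is at most $\min\{2^{n-1},\sum_{j\le d}\binom nj\}$; for $d\le4$ we also assume that the rank is at least $2+\log_2(n+1)$.

For every fixed $d$ the upper bound is asymptotically optimal, because rational sections exist as soon as the rank exceeds it by a factor $1+O(1/n)$. For arbitrary $n$ and $d$ it is optimal up to a factor $\sqrt{8d}$. To prove this we construct a degenerate quadric bundle with a point, defined over a field extension, which is $R$-equivalent to no other point.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q\to\PP^n$ be the \emph{quadric bundle} associated with a self-dual morphism
\begin{equation}\label{eq:q}
q\colon \cE(-d)\to\cE^\vee,
\qquad
\cE=\bigoplus_{i=0}^{N-1}\cO(-m_i),\quad m_i\ge0,\quad N\ge3.
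\end{equation}
Thus $Q\subset\PP_{\PP^n}(\cE)$ is defined by a symmetric matrix whose entry $(i,j)$ is a form of degree $d+m_i+m_j$. We call $N$ the \emph{rank} of $Q$. If all $m_i$ are zero, we say that $Q$ has \emph{degree} $d$; in this case $Q$ is a divisor of bidegree $(d,2)$ in $\PP^n\times\PP^{N-1}$.

Kuznetsov~\cite{Kuz}, extending a result of Bini, Kapustka and Kapustka~\cite{BKK}, proved that the birational class of $Q$ is determined by its rank and the sheaf $\Coker(q)$ with its self-duality, together with one parity invariant. These theorems, which were motivated by the rationality problem, produce birational maps between quadric bundles. Here we are concerned with the other half of that problem: to decide which quadric bundles are not stably birational to a projective space.

A generically smooth quadric bundle with a rational section is rational. The dimension count of Tsen and Lang~\cite{Lang} provides a section if $N>2^n$, and for much smaller $N$ if the degree is small. So the natural question is the following.

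\begin{question}\label{question}
Is the existence of a rational section the only reason for a very general quadric bundle of given rank and degree to be stably rational?
\end{question}

For $d=1$ the answer is negative: a general divisor of bidegree $(1,2)$ is rational, as one sees from the second projection, although the very general one has no section when $N\le n+1$. The main result of this paper is that for $d\ge3$ the answer is asymptotically positive. Set
\begin{equation}\label{eq:nu}
\nu(n,d):=\min\Bigl\{2^{n-1},\ \sum_{j=0}^{d}\binom nj\Bigr\}.
\end{equation}
The minimum equals the sum if $2d<n$, and $2^{n-1}$ otherwise. Recall that a variety is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of an affine space. Stably rational varieties have this property.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $d\ge3$, and $3\le N\le\nu(n,d)$. If $d\le4$, assume also that $N\ge2+\log_2(n+1)$. Then for any $m_i\ge0$ the quadric bundle associated with a very general self-dual morphism~\eqref{eq:q} is not retract rational. In particular, a very general divisor of bidegree $(d,2)$ in $\PP^n\times\PP^{N-1}$ is not stably rational.
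\end{theorem}

The next proposition, which only evaluates the classical dimension count, shows how close the bound $\nu(n,d)$ is to the best possible one.

\begin{proposition}\label{prop:sections}
Let $d\ge1$. Every quadric bundle of rank $N$ and degree $d$ over $\PP^n$ has a rational section if
\[
N>\binom{n+d}{d}
\qquad\text{or}\qquad
N>\sqrt{8d}\;\nu(n,d).
\]
Moreover, if $2d<n$ then $\nu(n,d)\ge\bigl(1-\frac{d^2}{n+1}\bigr)\binom{n+d}{d}$.
\end{proposition}

Thus, for fixed $d\ge3$ and $n\to\infty$, very general quadric bundles pass from being stably irrational to being rational at rank
\[
N=\bigl(1+O(1/n)\bigr)\,\frac{n^d}{d!}.
\]
For instance, a very general divisor of bidegree $(3,2)$ in $\PP^{100}\times\PP^{N-1}$ is stably irrational for $9\le N\le166751$ and rational for $N>176851$.

Our second result involves no counting. It answers Question~\ref{question} for $N\ge n+1$ up to a shift of the numerical data.

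\begin{theorem}\label{thm:shift}
Let $n\ge2$, $d\ge2$, and $N\ge n+1$. If some quadric bundle of rank $N$ and degree $d-2$ over $\PP^{n-1}$ has no rational section, then a very general quadric bundle of rank $N$ and degree $d$ over $\PP^n$ is not retract rational.
\end{theorem}

Both theorems rest on a general criterion, proved in~\S\ref{sec:isolated}. Let $P$ be a smooth projective variety, let $f$ be a section of a line bundle $\cL$, and let $\eta\in P$ be a scheme point with maximal ideal $\fm_\eta$ and residue field $F$. Trivialize $\cL$ near $\eta$. If $f\in\fm_\eta^2$, its class in $\Sym^2(\fm_\eta/\fm_\eta^2)$ is a quadratic form over $F$, which we call the \emph{normal form} of $f$ at $\eta$.

\begin{proposition}\label{prop:criterion}
Let $\cL$ be very ample and let $f_0,g\in H^0(P,\cL)$. Assume that a non-generic point $\eta\in P$ has the following properties:
\begin{enumerate}
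\item\label{it:form}
$F$ is the function field of a smooth projective variety $W$ with $\dim W>0$ and $H^0(W,\omega_W)\ne0$;
\item\label{it:aniso}
$f_0\in\fm_\eta^2$ and the normal form of $f_0$ at $\eta$ is anisotropic over $F$;
\item\label{it:value}
$g(\eta)$ is a nonzero value of this form.
\end{enumerate}
Then a very general divisor in $|\cL|$ is not retract rational.
\end{proposition}

The point of the criterion is that it concerns a single local ring. No resolution of the divisor $\{f_0=0\}$, and no information about its other singularities, is needed. In~\S\ref{sec:modifications} we produce quadric bundles satisfying it by pulling back an anisotropic form along a morphism of vector bundles that degenerates along $W$ (Theorem~\ref{thm:modification}). In the basic case this raises the degree of only $n+1$ of the diagonal coefficients, each by~$2$, and this is why almost all of the range left open by Proposition~\ref{prop:sections} is reached. The results stated here are deduced in~\S\ref{sec:proofs}.

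\begin{corollary}\label{cor:deformation}
Let $3\le d\le n$ and $n+2\le N\le\nu(n,d)$. The smooth divisors of bidegree $(d,2)$ in the complex variety $\PP^n\times\PP^{N-1}$ form a connected family of Fano manifolds, some of which are rational and some not stably rational. In particular, such families of Fano manifolds exist with arbitrarily large index.
\end{corollary}

We should say what is not proved. Question~\ref{question} is not answered completely: the ranks between the bounds of Theorem~\ref{thm:main} and Proposition~\ref{prop:sections} remain undecided, and so do the smallest ranks for $d=3,4$. Our construction gives nothing for $d=2$. We also make no claim about decompositions of the diagonal.

Let us compare these results with earlier work. Hassett, Pirutka and Tschinkel~\cite{HPT} treated divisors of bidegree $(2,2)$ in $\PP^2\times\PP^3$. Schreieder treated quadric surface bundles over $\PP^2$ in~\cite{S18}, and quadric bundles of higher dimension in~\cite{S19a,S19b}. Further bidegrees were obtained in~\cite{NO,FL}. In all these results the degree grows with the dimension.

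The closest work is that of Hotchkiss~\cite{Hot} on quintic hypersurfaces and of B\"ohning, Graf von Bothmer, Pirutka and Zhang~\cite{BBPZ} on quartics. The quintics of~\cite{Hot} are birational to quadric bundles of rank $n+2$ or $n+3$ over $\PP^n$ with cubic coefficients, so these ranks in Theorem~\ref{thm:main} are implicit there. The device of pulling back a diagonal form along a matrix of linear forms also appears in that paper. Hypersurfaces singular along a nonlinear subvariety, with a quadric bundle as normal cone, are used in~\cite{BBPZ}. Both papers work with unramified cohomology and rule out a decomposition of the diagonal. We use instead the specialization of $R$-equivalence, due to Koll\'ar~\cite{Kol} and Madore~\cite{Mad}. The idea of detecting irrationality by a non-uniruled stratum of a degeneration is familiar from the work of Nicaise and Shinder~\cite{NS}.

\smallskip

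\noindent{\bf Convention:}
The base field $\kk$ is uncountable, algebraically closed, and of characteristic different from~$2$. An element of a vector space of parameters is \emph{very general} if its coordinates are algebraically independent over a countable algebraically closed subfield $\kk_0\subset\kk$ over which the data under discussion are defined. A very general member of a family is then a base change of the geometric generic member of the family over $\kk_0$. Retract rationality of a variety, and isotropy of a quadratic form over its function field, are unaffected by extensions of algebraically closed fields, as one sees by spreading out and specializing.

\section{Isolated points and retract rationality}\label{sec:isolated}

Let $Y$ be a projective scheme over a field $F$. Recall that \emph{$R$-equivalence} on $Y(F)$ is the equivalence relation generated by $\gamma(a)\sim\gamma(a')$, where $\gamma\colon\PP^1_F\to Y$ is an $F$-morphism and $a,a'\in\PP^1(F)$. We say that a point is {\sf isolated} if it is the only element of its class.

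\subsection{Reminder on specialization}

The following lemma is known, see~\cite{Kol,Mad}. We include the argument to make clear that the special fiber may be arbitrarily singular.

\begin{lemma}\label{lem:specialization}
Let $\cY$ be a projective scheme over $F[[s]]$ and let $\gamma$ be a morphism from $\PP^1_{F((s))}$ to its generic fiber. For any $a,a'\in\PP^1(F((s)))$ the reductions of $\gamma(a)$ and $\gamma(a')$ are $R$-equivalent on the special fiber of $\cY$.
\end{lemma}

\begin{proof}
There is a sequence of blowups of closed points $S\to\PP^1_{F[[s]]}$ such that $\gamma$ extends to a morphism $S\to\cY$. The points $a$ and $a'$ extend to sections of $S$. So it is enough to check that any two $F$-points of the special fiber of $S$ are $R$-equivalent on that fiber.

This holds for $\PP^1_{F[[s]]}$. Assume it holds for a regular surface $S$, and let $S'$ be the blowup of a closed point $p\in S$. Every nonconstant morphism from $\PP^1_F$ to the special fiber of $S$ lifts to $S'$. If two distinct $F$-points of $S'$ have the same image in $S$, this image is $p$. Then $p$ is an $F$-point and both points lie on the exceptional curve, which is isomorphic to $\PP^1_F$. Hence chains of rational curves lift from $S$ to $S'$, and the claim holds for $S'$.
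\end{proof}

\subsection{Anisotropic singularities}

We keep the notation of Proposition~\ref{prop:criterion}. Let $Y=\{f_0=0\}\subset P$, and denote by $\Phi$ the normal form of $f_0$ at $\eta$. The canonical morphism $\Spec F\to Y$ is an $F$-point of $Y_F$, which we also denote by $\eta$.

\begin{lemma}\label{lem:isolated}
If conditions~\eqref{it:form} and~\eqref{it:aniso} of Proposition~\textup{\ref{prop:criterion}} hold, the point $\eta\in Y(F)$ is isolated.
\end{lemma}

\begin{proof}
Let $\gamma\colon\PP^1_F\to Y_F$ be an $F$-morphism taking an $F$-point to $\eta$. Choose a coordinate $\tau$ on $\PP^1_F$ vanishing at this point. We must show that $\gamma$ is constant. It induces a local $\kk$-homomorphism
\[
\gamma^*\colon\cO_{P,\eta}\to F[\tau]_{(\tau)},
\]
which is the identity on residue fields and takes $f_0$ to zero.

Let $v_1,\dots,v_r$ be a regular system of parameters of $\cO_{P,\eta}$ and write $f_0=\sum a_{ij}v_iv_j$. Assume that not all $\gamma^*v_i$ vanish, and let $\mu$ be the least of their orders in $\tau$. The coefficients of $\tau^\mu$ in the $\gamma^*v_i$ form a nonzero vector $c\in F^r$, and the coefficient of $\tau^{2\mu}$ in $\gamma^*f_0$ is $\Phi(c)$. This contradicts anisotropy. Thus $\gamma^*\fm_\eta=0$, and $\gamma^*$ factors through a $\kk$-homomorphism
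\[
\iota\colon F\to F[\tau]_{(\tau)}
\]
which reduces to the identity modulo $\tau$. It remains to prove that $\iota(F)\subset F$.

Assume the contrary. In characteristic $p>0$, replace $\tau^p$ by $\tau$ as long as $\iota(F)\subset F(\tau^p)$. After this, in any characteristic, the derivation $\partial_\tau$ does not vanish on $\iota(F)$. Since $W$ is projective, $\iota$ defines a morphism
\[
\delta\colon U\times\PP^1\to W,
\]
where $U\subset W$ is a dense open subset. Its restriction to $U\times\{0\}$ is the inclusion, so $d\delta$ is generically surjective.

Let $\omega$ be a nonzero regular form of top degree $m=\dim W$ on $W$. The component of $\delta^*\omega$ in $\Omega^{m-1}_U\boxtimes\Omega^1_{\PP^1}$ is zero, because $\PP^1$ has no regular $1$-forms. So the contraction of $\delta^*\omega$ with $\partial_\tau$ vanishes. As $d\delta$ is generically surjective and $\omega\ne0$, it follows that $d\delta(\partial_\tau)=0$. This is a contradiction.
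\end{proof}

\subsection{Proof of Proposition~\ref{prop:criterion}}

Let $\kk_0$ be a countable algebraically closed field of definition of $P$, $\cL$, $f_0$, and $g$, and let $h\in H^0(P,\cL)$ be very general. Consider the projective $\kk[[t]]$-scheme
\[
\cY=\{f_0-t^2g+t^3h=0\}\subset P\times\Spec\kk[[t]].
\]
Its special fiber is $Y$. The coordinates of the section $f_0-t^2g+t^3h$ are algebraically independent over $\kk_0$, so the generic fiber $X$ of $\cY$ is a base change of the generic divisor in $|\cL|$. We have $\dim P\ge2$, hence $X$ is smooth and geometrically integral by Bertini's theorem.

\smallskip
{\bf Step 1.}
We show that $\eta$ lifts to an $F[[t]]$-point of $\cY$. The extension $F/\kk$ is separable, so there is a $\kk$-isomorphism of the completion of $\cO_{P,\eta}$ with $F[[v_1,\dots,v_r]]$ inducing the identity on $F$. By~\eqref{it:value} we have $g(\eta)=\Phi(c)$ for some nonzero $c\in F^r$. Substituting $v_i=tw_i$ we obtain
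\[
f_0-t^2g+t^3h=t^2\bigl(\Phi(w)-\Phi(c)+t\Psi(t,w)\bigr),
\qquad \Psi\in F[w][[t]].
\]
The form $\Phi$ is anisotropic, hence non-degenerate, so its gradient at $c$ is nonzero. By Hensel's lemma the expression in parentheses has a zero $w(t)\in F[[t]]^r$ with $w(0)=c$. Then $v=tw(t)$ is the required lift.

\smallskip
{\bf Step 2.}
Assume that a very general divisor in $|\cL|$ is retract rational. Then $X$ becomes retract rational over a finite extension $K$ of $\kk((t))$. As $\kk$ is algebraically closed, $K=\kk((s))$ for a uniformizer $s$. So there are a dense open subset $U\subset X_K$, an open subset $V\subset\A^M_K$, and morphisms
\[
U\xrightarrow{\ i\ }V\xrightarrow{\ \rho\ }U,\qquad \rho\circ i=\mathrm{id}.
\]
Enlarging $K$, we may choose a point $p'\in U(K)$. Its reduction is a $\kk$-point of $Y$. Since $\dim W>0$, this reduction differs from $\eta$ as an element of $Y(F)$.

Step~1 gives a point $p\in X(F((s)))$ with reduction $\eta$. By the implicit function theorem, every $s$-adic neighborhood of $p$ is Zariski dense in the smooth integral variety $X_{F((s))}$. So we may move $p$ into $U$ without changing its reduction.

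Now restrict $\rho$ to a line through $i(p)$ and $i(p')$. Since $X$ is projective, this gives a morphism $\PP^1_{F((s))}\to X_{F((s))}$ taking two rational points to $p$ and $p'$. By Lemma~\ref{lem:specialization} the reductions of $p$ and $p'$ are $R$-equivalent in $Y(F)$. This contradicts Lemma~\ref{lem:isolated}. \qed

\section{Modifications of quadratic forms}\label{sec:modifications}

Let $x_0,\dots,x_n$ be coordinates on $\PP^n$ and let $y_0,\dots,y_{N-1}$ be the fiber coordinates of $\cE$. In this section we construct quadratic forms to which Proposition~\ref{prop:criterion} applies.

\subsection{Anisotropic forms on complete intersections}

We start with the standard source of anisotropic forms.

\begin{lemma}\label{lem:monomials}
Let $c_1,\dots,c_r$ be Laurent monomials in $t_1,\dots,t_m$ whose exponent vectors are distinct modulo~$2$. Then the form $\sum c_iv_i^2$ is anisotropic over $\kk(t_1,\dots,t_m)$.
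\end{lemma}

\begin{proof}
Let $v_i$ be polynomials, not all zero. The lexicographically leading exponents of the nonzero terms $c_iv_i^2$ are distinct modulo~$2$, so the largest of them cannot cancel.
\end{proof}

Fix integers $e\ge1$, $b\ge2$, and $1\le\ell\le n+b-2$. For a collection $u=(u_1,\dots,u_\ell)$ of forms of bidegree $(e,1)$ in $x_0,\dots,x_n$ and $y_0,\dots,y_{b-1}$, denote by
\[
W(u)\subset\PP^n\times\PP^{b-1}
\]
its zero scheme. We identify such forms with their restrictions to the chart $A=\{x_0=y_0=1\}$, that is, with polynomials of degree at most $e$ in $x_1,\dots,x_n$ and at most $1$ in $y_1,\dots,y_{b-1}$. We call $u$ {\sf regular} if $W(u)\cap A$ is smooth and irreducible of codimension $\ell$, and then we denote its function field by $F(u)$.

By Bertini's theorem, a general $u$ is regular, and the whole of $W(u)$ is a smooth irreducible variety of dimension $n+b-1-\ell>0$. By adjunction,
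\begin{equation}\label{eq:canonical}
\omega_{W(u)}\cong\cO(e\ell-n-1,\ \ell-b)\big|_{W(u)}.
\end{equation}
The next lemma allows us to test anisotropy on a special complete intersection, which may well be rational.

\begin{lemma}\label{lem:anisotropy}
Let $\varphi$ be a quadratic form with coefficients in $\kk[x_1,\dots,x_n]$. If $\varphi$ is anisotropic over $F(u^0)$ for one regular collection $u^0$, then it is anisotropic over $F(u)$ for very general $u$.
\end{lemma}

\begin{proof}
Let $u'$ be very general, where the field $\kk_0$ contains the coefficients of $\varphi$ and $u^0$. Then $W(u^0+tu')$ is a base change of the generic complete intersection to $\kk((t))$. If the lemma fails, $\varphi$ has a nontrivial zero over the function field of $W(u^0+tu')_K$ for some finite extension $K=\kk((s))$ of $\kk((t))$.

Consider the local ring of $A\times\Spec\kk[[s]]$ at the generic point of the subvariety $W(u^0)\cap A$ of the special fiber. Since $u^0$ is regular, the elements $s$ and $u_i^0+tu_i'$ form a regular system of parameters in it. Its quotient by the $u^0_i+tu_i'$ is therefore a discrete valuation ring with uniformizer $s$ and residue field $F(u^0)$. The fraction field of this ring is the function field of the integral variety $W(u^0+tu')_K$. Rescale the zero of $\varphi$ so that its coordinates are integral and one of them is a unit. Its reduction is a nontrivial zero of $\varphi$ over $F(u^0)$, a contradiction.
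\end{proof}

\subsection{Modification theorem}

Now we can prove the main result of this section. In the statement, a polynomial of negative degree is understood to be zero.

\begin{theorem}\label{thm:modification}
Let $d,e\ge1$ and $2\le b\le N$, and let $\ell$ be an integer such that
\begin{equation}\label{eq:ell}
\max\{b,\ (n+1)/e\}\le\ell\le n+b-2.
\end{equation}
Set $r=\ell+N-b$. Set $e_i=e$ for $1\le i\le\ell$ and $e_i=0$ for $\ell<i\le r$. Let
\[
\varphi=\sum_{i,j=1}^{r}a_{ij}v_iv_j,
\qquad
a_{ij}\in\kk[x_1,\dots,x_n],\quad \deg a_{ij}\le d-e_i-e_j,
\]
be a quadratic form which is anisotropic over $F(u^0)$ for some regular collection $u^0$ of $\ell$ forms of bidegree $(e,1)$. Then for any $m_i\ge0$ the quadric bundle associated with a very general self-dual morphism~\eqref{eq:q} is not retract rational.
\end{theorem}

\begin{proof}
The quadric bundles in question are the divisors of the line bundle
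\[
\cL=\cO_P(2)\otimes\cO_{\PP^n}(d)
\qquad\text{on}\qquad
P=\PP_{\PP^n}(\cE).
\]
It is very ample because $\cE^\vee$ is globally generated and $d\ge1$. The part of $P$ over $\{x_0\ne0\}$ is $\A^n\times\PP^{N-1}$. As $m_i\ge0$, every quadratic form in $y_0,\dots,y_{N-1}$ whose coefficients are polynomials of degree at most $d$ on $\A^n$ extends to a section of $\cL$.

Choose a very general collection $u$, let $W=W(u)$, and set
\begin{equation}\label{eq:f0}
f_0=\varphi(u_1,\dots,u_\ell,\ y_b,\dots,y_{N-1}),
\qquad
g=a_{11}y_0^2.
\end{equation}
The bounds on $\deg a_{ij}$ show that $f_0$ and $g$ are sections of $\cL$. Let $\eta\in P$ be the generic point of the subvariety
\[
\{u_1=\dots=u_\ell=y_b=\dots=y_{N-1}=0\}
\]
of the chart $\{x_0=y_0=1\}$. This subvariety is $W\cap A$, so the residue field of $\eta$ is $F(u)$. We check the three conditions of Proposition~\ref{prop:criterion}.

By~\eqref{eq:canonical} and~\eqref{eq:ell}, the monomial $x_0^{e\ell-n-1}y_0^{\ell-b}$ defines a nonzero section of $\omega_W$, and $\dim W>0$. This is~\eqref{it:form}.

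The $r$ functions $u_1,\dots,u_\ell,y_b,\dots,y_{N-1}$ form a regular system of parameters at $\eta$. Hence $f_0\in\fm_\eta^2$, and its normal form is $\varphi$, considered over $F(u)$. It is anisotropic by Lemma~\ref{lem:anisotropy}. This is~\eqref{it:aniso}.

Finally, $g(\eta)=\varphi(1,0,\dots,0)$, which is nonzero by anisotropy. This is~\eqref{it:value}.
\end{proof}

\begin{remark}
When $\ell=b$ and all $m_i=0$, the construction has a simple description in terms of cokernel sheaves. The collection $u$ defines a generically bijective morphism
\[
\mathbf{u}\colon\cO^{\oplus N}\to\cO(e)^{\oplus b}\oplus\cO^{\oplus(N-b)},
\]
and the form~\eqref{eq:f0} is $\mathbf{u}^\vee\circ\varphi\circ\mathbf{u}$. Its cokernel sheaf has a filtration with factors $\Coker(\mathbf{u})(-d)$, $\Coker(\varphi)$, and $\Coker(\mathbf{u}^\vee)$. The two outer factors are supported on the divisor $\{\det\mathbf{u}=0\}$, the image of $W$ in $\PP^n$. So a hyperbolic extension in the sense of~\cite{Kuz} preserves the cokernel sheaf and adds hyperbolic planes to the generic fiber, whereas the modification~\eqref{eq:f0} preserves the generic fiber and adds a dual pair of factors to the cokernel sheaf.
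\end{remark}

\section{Stable rationality of quadric bundles on projective spaces}\label{sec:proofs}

\subsection{Rational sections}

We first establish the upper bounds.

\begin{proof}[Proof of Proposition~\textup{\ref{prop:sections}}]
Assume that a quadric bundle of rank $N$ and degree $d$ has no rational section. Substitute into its equation $N$ forms of degree $D\ge0$ with unknown coefficients. The vanishing of the result is a system of $\binom{n+2D+d}{n}$ homogeneous equations in $N\binom{n+D}{n}$ unknowns, and it has no nontrivial solution. Therefore
\begin{equation}\label{eq:tsen}
N\binom{n+D}{n}\le\binom{n+2D+d}{n}
\qquad\text{for all } D\ge0.
\end{equation}
For $D=0$ this gives $N\le\binom{n+d}{d}$. Letting $D\to\infty$ gives $N\le2^n$. If $2d\ge n$, then $2^n=2\nu(n,d)\le\sqrt{8d}\,\nu(n,d)$, as required.

Assume now that $2d<n$. Multiply~\eqref{eq:tsen} by $z^{2D}$, where $0<z<1$, and sum over $D$. We obtain
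\[
N(1-z^2)^{-n-1}\le z^{-d}(1-z)^{-n-1},
\qquad\text{that is,}\qquad
N\le z^{-d}(1+z)^{n+1}.
\]
Take $z=d/(n+1-d)$ and use the inequality
\[
\frac{m^m}{d^d(m-d)^{m-d}}\le\sqrt{8d(1-d/m)}\;\binom md,
\qquad 0<d<m,
\]
see~\cite[Chapter~10, Lemma~7]{MS}, with $m=n+1$. This yields
\[
N\le\sqrt{8d}\,\binom{n+1}{d}
=\sqrt{8d}\,\left(\binom nd+\binom n{d-1}\right)
\le\sqrt{8d}\;\nu(n,d).
\]
Finally, for $2d<n$ we have
\[
\frac{\nu(n,d)}{\binom{n+d}{d}}
\ge\frac{\binom nd}{\binom{n+d}{d}}
=\prod_{j=0}^{d-1}\Bigl(1-\frac{d}{n+d-j}\Bigr)
\ge1-\frac{d^2}{n+1}.
\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:shift} and Corollary~\ref{cor:deformation}}

To prove the theorems it is enough to exhibit the data required in Theorem~\ref{thm:modification}. The collections $u^0$ below are written on the chart $x_0=y_0=1$.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
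We distinguish three cases, which together cover the assumptions of the theorem.

\smallskip
{\bf Case 1:} $n+1\le N\le\nu(n,d)$.
Take $e=1$ and $b=\ell=n+1$, so that~\eqref{eq:ell} holds and $r=N$. Let $u^0$ consist of the $n+1$ polynomials
\[
y_i-x_iy_{i-1}\quad(1\le i\le n-1),
\qquad
1-x_ny_{n-1},
\qquad
y_n.
\]
They express $y_1,\dots,y_n$ as polynomials in $x$ and impose the single relation $x_1\cdots x_n=1$. So $u^0$ is regular and $W(u^0)\cap A$ is a torus with character lattice $\Lambda=\ZZ^n/\ZZ(1,\dots,1)$.

For $S\subset\{1,\dots,n\}$ set $x_S=\prod_{i\in S}x_i$. Two distinct subsets give the same class in $\Lambda/2\Lambda$ if and only if they are complementary. Hence the monomials $x_S$ with $|S|\le d$ represent exactly $\nu(n,d)$ classes. As $n\ge3$, the classes of $1,x_1,\dots,x_n$ are distinct. We can therefore choose $N$ such monomials $c_1,\dots,c_N$ in distinct classes, with
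\[
(c_1,\dots,c_{n+1})=(1,x_1,\dots,x_n).
\]
The first $n+1$ of them have degree at most $1\le d-2$, and the others have degree at most $d$. The form $\varphi=\sum c_iv_i^2$ is anisotropic over $F(u^0)$ by Lemma~\ref{lem:monomials}, so Theorem~\ref{thm:modification} applies.

\smallskip
{\bf Case 2:} $2+\log_2(n+1)\le N\le n$.
Take $e=1$, $b=N$, and $\ell=n+1$, so that~\eqref{eq:ell} holds and $r=n+1$. Since $n<2^{N-2}$, each $i\in\{1,\dots,n\}$ can be written uniquely as
\[
i=2^{j(i)-1}+i',\qquad 0\le i'<2^{j(i)-1},\quad 1\le j(i)\le N-2.
\]
Let $u^0$ consist of the $n+1$ polynomials
\[
x_i-x_{i'}y_{j(i)}\quad(1\le i\le n),
\qquad
y_{N-1}.
\]
Then $W(u^0)\cap A$ is the affine space with coordinates $y_1,\dots,y_{N-2}$. On it $x_i$ is the squarefree monomial whose exponents are the binary digits of $i$. So the form with diagonal coefficients $1,x_1,\dots,x_n$ is anisotropic over $F(u^0)$ by Lemma~\ref{lem:monomials}. These coefficients have degree at most $d-2$, and Theorem~\ref{thm:modification} applies.

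\smallskip
{\bf Case 3:} $d\ge5$ and $3\le N\le n$.
Take $e=2$, $b=N$, and $\ell=\max\{N,\lceil(n+1)/2\rceil\}$. Then $\ell\le n$, so~\eqref{eq:ell} holds, and $r=\ell$. Set $m=n+N-1-\ell$. For either value of $\ell$ we have $2\ell\le n+N$, hence $m\ge\ell-1$. Let $u^0$ consist of the $\ell$ polynomials
\[
y_1,\dots,y_{N-1},\qquad x_{m+1},\dots,x_n.
\]
Then $F(u^0)=\kk(x_1,\dots,x_m)$, and the form with diagonal coefficients $1,x_1,\dots,x_{\ell-1}$ is anisotropic over this field. These coefficients have degree at most $1\le d-4$, and Theorem~\ref{thm:modification} applies once more.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:shift}}]
A quadric bundle of rank $N$ and degree $d-2$ over $\PP^{n-1}$ without rational sections gives an anisotropic form $\varphi$ of rank $N$ over $\kk(x_1,\dots,x_{n-1})$, whose coefficients are polynomials of degree at most $d-2$. Take $e=1$ and $b=\ell=N$. The inequalities~\eqref{eq:ell} hold because $N\ge n+1$ and $n\ge2$. The collection $u^0=(y_1,\dots,y_{N-1},x_n)$ is regular, with $F(u^0)=\kk(x_1,\dots,x_{n-1})$. It remains to apply Theorem~\ref{thm:modification}.
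\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:deformation}}]
The anticanonical bundle of a smooth divisor of bidegree $(d,2)$ is the restriction of $\cO(n+1-d,N-2)$, which is ample. A very general such divisor is not stably rational by Theorem~\ref{thm:main}.

Consider the subsystem of equations $\sum a_{ij}y_iy_j$ with $a_{00}=0$. Its base locus is the section $\PP^n\times\{(1:0:\dots:0)\}$, and a general member is smooth away from it by Bertini's theorem. A general member is also smooth along the section, because the $N-1\ge n+1$ general forms $a_{01},\dots,a_{0,N-1}$ have no common zero. Its generic fiber over $\PP^n$ is a smooth quadric with a rational point, so it is rational.

For the last assertion take $d=3$, $n\ge4$, and $N=2n-2$. Then $n+2\le N\le\nu(n,3)$, and the anticanonical class is divisible by $n-2$.
\end{proof}

\end{document}
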